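\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{A two-phase problem with two different operators:\\ hidden divergence structure and Lipschitz regularity\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two-phase free boundary problems of Bernoulli type have Lipschitz solutions when one elliptic operator governs both phases. If each phase has its own operator then the Alt--Caffarelli--Friedman formula is lost. Lipschitz continuity is then known in the plane, and it fails in dimension four. We settle the remaining dimension. In $\R^3$, viscosity solutions are Lipschitz for any two uniformly elliptic linear operators with continuous coefficients, provided the free boundary condition is asymptotically linear and isotropic at large slopes, as Bernoulli's law is. No closeness of the operators is assumed. The proof rests on an algebraic fact: in three variables, two elliptic operators with constant coefficients differ, after normalisation, by a product of two directional derivatives. One derivative of the solution of the limiting transmission problem therefore solves an equation in divergence form, wherever the interface may be. As a by-product, equations in non-divergence form in $\R^3$ whose coefficients switch arbitrarily between two matrices have $C^{1,\alpha}$ solutions.
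\end{abstract}

\tableofcontents

\bigskip
\noindent\textbf{Note to the reader:}
The two main theorems are stated in Section~\ref{sec:intro}. Section~\ref{sec:discuss} explains the obstacles, outlines the argument, and reviews earlier work. Definitions are in Section~\ref{sec:background} and proofs in Sections~\ref{sec:div}--\ref{sec:lip}. The classical estimates we quote are listed in Appendix~\ref{sec:tools}.

\section{Introduction and statement of the results}\label{sec:intro}

The regularity theory of two-phase free boundary problems starts from one estimate. If $u$ is harmonic in $\{u>0\}$ and in $\{u<0\}$, and its slopes on the two sides of the interface obey Bernoulli's law $|\nabla u^+|^2-|\nabla u^-|^2=1$, then $u$ is Lipschitz. Alt, Caffarelli, and Friedman proved this with their monotonicity formula \cite{ACF}, and blow-up analysis of the interface depends on it.

That formula needs the same operator in both phases, which excludes two anisotropic media in contact. In this paper we consider two unrelated operators $L_\pm=\tr(A_\pm(x)D^2)$ in the unit ball $B_1\subseteq\R^3$, where
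\[
A_\pm\in C(\overline{B_1})\text{ are symmetric and }\lambda I\le A_\pm\le\Lambda I
\]
for some $0<\lambda\le\Lambda$. Given $f_\pm\in C(\overline{B_1})$, the problem is
\begin{equation}\label{eq:fbp}
\left\{
\begin{aligned}
L_+u&=f_+ &&\text{in }\{u>0\},\\
L_-u&=f_- &&\text{in }\{u<0\},\\
|\nabla u^+|&=g(x,p)\,|p| &&\text{on the interface},
\end{aligned}
\right.
\end{equation}
where $p$ is the gradient of $u$ taken from the negative side. Only large slopes matter. We assume that the \emph{jump function} $g>0$ is defined and $C^1$ in $p$ for $|p|\ge K_0$, where $K_0>0$, and that for some $\gamma\in(0,1]$
\begin{equation}\label{eq:g}
\lim_{|p|\to\infty}\sup_{x}\big(|g(x,p)-1|+|p|\,|\nabla_pg(x,p)|\big)=0,
\qquad |g(x,p)-g(y,p)|\le K_0|x-y|^\gamma .
\end{equation}
This covers Bernoulli's law $|\nabla u^+|^2-|\nabla u^-|^2=Q(x)$ with $Q$ H\"older continuous. It also covers every condition $|\nabla u^+|=G(|\nabla u^-|)$ with $G'(t)\to1$ as $t\to\infty$. Any other positive limit is reduced to $1$ by rescaling $u^+$.

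At large slopes the gradient is thus almost continuous, and $u$ almost solves a linear equation in non-divergence form with coefficients $A_+\one(u>0)+A_-\one(u<0)$. We know nothing about where these coefficients jump. For general measurable coefficients in $\R^3$ there is no gradient bound \cite{Safonov}, not even in $L^1$ \cite{LST}. Two questions follow.

\textbf{Question 1:} Is there a gradient estimate in $\R^3$ when the coefficients switch, in an arbitrary way, between only two matrices?

\textbf{Question 2:} Are solutions of \eqref{eq:fbp} Lipschitz in $\R^3$, as they are in the plane?

Both answers come from one observation. If $A_\pm$ are constant $3\times3$ matrices then there are a number $\kappa>0$ and vectors $\xi,\eta$ such that
\begin{equation}\label{eq:factor}
\kappa L_--L_+=\partial_\xi\partial_\eta .
\end{equation}
An equation that switches between the two operators can therefore be written as $L_+w+\chi\,\partial_\eta(\partial_\xi w)=0$ with $0\le\chi\le1$. Differentiating along $\xi$ shows that $y=\partial_\xi w$ solves
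\begin{equation}\label{eq:div}
\nabla\cdot\big((A_++\chi\,\xi\otimes\eta)\nabla y\big)=0,
\end{equation}
where $(\xi\otimes\eta)_{ij}=\xi_i\eta_j$. This equation is uniformly elliptic and in divergence form, and $\chi$ only needs to be measurable.

\begin{theorem}\label{thm:linear}
There exists $\alpha=\alpha(\lambda,\Lambda)\in(0,1)$ with the following property. Let $N\ge0$ and let $u\in C(B_1)$, $B_1\subseteq\R^3$, be a bounded viscosity solution of
\begin{equation}\label{eq:ineq}
\min(L_+u,\,L_-u)\le N\qquad\text{and}\qquad\max(L_+u,\,L_-u)\ge-N .
\end{equation}
Then $\|u\|_{C^{1,\alpha}(B_{1/2})}\le C\,(\|u\|_{L^\infty(B_1)}+N)$, where $C$ depends only on $\lambda$, $\Lambda$, and the modulus of continuity of $A_\pm$.
\end{theorem}

\begin{theorem}\label{thm:lip}
Suppose that \eqref{eq:g} holds. Every bounded viscosity solution of \eqref{eq:fbp} in $B_1\subseteq\R^3$ is Lipschitz in $B_{1/2}$, with
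\[
\|\nabla u\|_{L^\infty(B_{1/2})}\le C\,\big(1+\|u\|_{L^\infty(B_1)}\big),
\]
where $C$ depends only on $A_\pm$, $f_\pm$, and $g$.
\end{theorem}

Both theorems are false in dimensions four and higher, as Example~\ref{ex:four} recalls. For this class of problems Lipschitz regularity therefore holds for all pairs of operators exactly in dimensions at most three. The exponent in Theorem~\ref{thm:lip} is also optimal, since the gradient jumps across the interface.

\section{Discussion: difficulties, overview, and related literature}\label{sec:discuss}

The main difficulty is that the phases cannot be studied one at a time. The monotonicity formula says that two disjointly supported subharmonic functions cannot both vanish more slowly than linearly at a point. For two different operators this is no longer true in general: Soave and Terracini \cite{ST} obtain an anisotropic formula and show that its optimal exponent can be strictly smaller than the classical one. Any proof must then use the free boundary condition, on an interface whose regularity is unknown.

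We take our way around this from the work of Remond-Tiedrez, Smith, and Stechmann \cite{RSS} on potential vorticity inversion in a cloudy atmosphere. Their equation also changes coefficients across an unknown interface. They absorb the switch into the equation, which becomes
\[
\Delta p+\tfrac12\partial_3\min(M-\partial_3p,\,0)=PV_e
\]
and derives from a convex energy. They then differentiate it and apply De Giorgi's theorem, without ever locating the interface. This succeeds because their switch only affects the term $\partial_3(\partial_3p)$. Identity \eqref{eq:factor} says that in $\R^3$ \emph{every} switch between two operators has this form, up to replacing $\partial_3\partial_3$ by $\partial_\xi\partial_\eta$. We give up the symmetry of the coefficients, which De Giorgi's theorem does not need.

Two difficulties remain. First, viscosity solutions of \eqref{eq:ineq} have no weak derivatives to begin with, so \eqref{eq:div} is not available for them. In Section~\ref{sec:div} we approximate them by $H^2$ solutions, obtained by minimising a convex energy. Second, the gradient of a solution of \eqref{eq:fbp} does jump, so Theorem~\ref{thm:linear} only applies in a limit. In Section~\ref{sec:compact} we show that it applies to limits of large solutions and also to limits of flat ones. In Section~\ref{sec:lip} we combine the two limits: at each scale, a large solution either stops growing or becomes flat, and flat solutions stay flat.

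We now turn to the literature. With a single operator, Lipschitz continuity goes back to \cite{ACF}, and right-hand sides are treated in \cite{CJK}. De Silva and Savin \cite{DS} proved it without a monotonicity formula, for a fully nonlinear operator and an asymptotically linear jump condition. See \cite{FL} for a recent result for the $p$-Laplacian.

With two operators the closest result is that of Caffarelli, De Silva, and Savin \cite{CDS}. They prove Lipschitz continuity in the plane by a two-dimensional argument, for a wider class of jump conditions than ours. Regularity of the interface for two operators is studied in \cite{Feldman,AM}. Fern\'andez-Real \cite{FR} recently constructed non-Lipschitz solutions in $\R^4$ while studying the Bellman equation. To our knowledge Question 2 was open. Question 1 arises in free transmission problems, where gradient estimates have been obtained for operators close to each other \cite{PS}.

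Several ingredients of our proof are borrowed. That a derivative of a solution may solve an equation in divergence form is the classical mechanism behind the planar theory of Morrey \cite{Morrey}. The algebra behind \eqref{eq:factor} is the middle eigenvalue condition familiar from the theory of twinning \cite{BJ}. The dichotomy of Section~\ref{sec:lip} follows \cite{DS}, the linearisation about flat solutions follows \cite{DeSilva,DFS}, and the treatment of test functions with vanishing gradient follows \cite{IS}. The new point is that \eqref{eq:factor} brings the planar mechanism to three dimensions, which supplies the estimate these methods lacked.

Our method has a limit which should be stated plainly. The Bellman equation with two operators leads to \eqref{eq:fbp} with $g=(A_-p\cdot p)/(A_+p\cdot p)$. Unless $A_\pm$ are proportional, this depends on the direction of $p$ at leading order and is not covered by \eqref{eq:g}. We do not decide whether solutions of that equation are $C^{2,1}$ in $\R^3$, a question left open in \cite{FR}.

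\section{Background and formulation of the two-phase problem}\label{sec:background}

In this section we define solutions and record how they rescale. We write $s^\pm=\max(\pm s,0)$, and $\M^\pm$ are Pucci's extremal operators with constants $\lambda,\Lambda$.

\begin{definition}[Viscosity solution]\label{def:sol}
A function $u\in C(B_1)$ is a \emph{solution} of \eqref{eq:fbp} if $L_\pm u=f_\pm$ in $\{\pm u>0\}$ in the viscosity sense and if the following holds. Let $a>0$ and let $\psi$ be $C^2$ near $x_0$, with $u(x_0)=\psi(x_0)=0$ and $|\nabla\psi(x_0)|\ge K_0$. Then
\begin{align*}
a\psi^+-\psi^-\le u\text{ near }x_0\quad&\Longrightarrow\quad a\le g(x_0,\nabla\psi(x_0)),\\
a\psi^+-\psi^-\ge u\text{ near }x_0\quad&\Longrightarrow\quad a\ge g(x_0,\nabla\psi(x_0)).
\end{align*}
\end{definition}

Viscosity solutions in the usual sense \cite{DFS} satisfy this definition. The usual definition tests only at points of $\partial\{u>0\}$. At any other zero it imposes the equation for $L_-$ in a neighbourhood, where $u\le0$. Hence $u$ is differentiable there with zero gradient, and none of our test functions can touch it.

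\begin{lemma}[Rescaling]\label{lem:scale}
Let $u$ be a solution, $B_r(z)\subseteq B_1$, and $\ell,c>0$. Then
\[
v(x)=\frac1{r\ell}\Big(\frac{u^+}{c}-u^-\Big)(z+rx)
\]
is a solution in $B_1$. Its coefficients are $A_\pm(z+rx)$, its right-hand sides are $\frac r{c\ell}f_+(z+rx)$ and $\frac r\ell f_-(z+rx)$, and its jump function is $c^{-1}g(z+rx,\ell q)$, defined for $|q|\ge K_0/\ell$.
\end{lemma}
\begin{proof}
Let $\Psi(z+rx)=r\ell\,\psi(x)$. Then $a\psi^+-\psi^-$ touches $v$ if and only if $ac\,\Psi^+-\Psi^-$ touches $u$ from the same side. The equations in the two phases follow from the chain rule.
\end{proof}

The limits of such rescalings will belong to the following class.

\begin{definition}[Switching class]\label{def:S}
For constant matrices $A_\pm$ we denote by $\mathcal S(A_+,A_-)$ the set of continuous viscosity solutions of $\min(L_+u,L_-u)\le0\le\max(L_+u,L_-u)$.
\end{definition}

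\section{Divergence formulation and regularity in the switching class}\label{sec:div}

In this section we prove Theorem~\ref{thm:linear}. Until its final proof the matrices $A_\pm$ are constant, and $C$ depends only on $\lambda$ and $\Lambda$. We begin with the algebra, which is the one essential use of the dimension.

\begin{lemma}[Factorisation]\label{lem:factor}
There exist $\kappa\in[\lambda/\Lambda,\Lambda/\lambda]$ and $\xi,\eta\in\R^3$ with $|\xi|,|\eta|\le C$ such that
\[
\kappa A_--A_+=\tfrac12(\xi\otimes\eta+\eta\otimes\xi).
\]
In particular \eqref{eq:factor} holds.
\end{lemma}
\begin{proof}
Let $\mu_1\le\mu_2\le\mu_3$ be the eigenvalues of $S=A_+^{-1/2}A_-A_+^{-1/2}$, with orthonormal eigenvectors $s_1,s_2,s_3$. They lie in $[\lambda/\Lambda,\Lambda/\lambda]$. Set $\kappa=1/\mu_2$, $t_1=(1-\kappa\mu_1)^{1/2}$, and $t_3=(\kappa\mu_3-1)^{1/2}$. Then
\[
\kappa S-I=t_3^2\,s_3\otimes s_3-t_1^2\,s_1\otimes s_1 .
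\]
It remains to take $\xi=A_+^{1/2}(t_3s_3+t_1s_1)$ and $\eta=A_+^{1/2}(t_3s_3-t_1s_1)$.
\end{proof}

We can now differentiate the equation without differentiating the switch.

\begin{lemma}[Equation satisfied by one derivative]\label{lem:eq}
Let $w\in H^2(B_1)$ satisfy $(L_+w)(L_-w)\le0$ almost everywhere, and let $y=\partial_\xi w$. There is a measurable $\chi:B_1\to[0,1]$ such that
\begin{equation}\label{eq:Lw}
L_+w=-\chi\,\partial_\eta y\quad\text{almost everywhere}
\end{equation}
and such that $y$ is a weak solution of \eqref{eq:div}. The matrix $\mathcal A=A_++\chi\,\xi\otimes\eta$ satisfies $|\mathcal A|\le C$ and $\mathcal Av\cdot v\ge\frac{\lambda^2}{\Lambda}|v|^2$.
\end{lemma}
\begin{proof}
Set $\chi=L_+w/(L_+w-\kappa L_-w)$ where the denominator is nonzero. Elsewhere $L_+w=L_-w=0$ and we set $\chi=0$. The sign condition gives $0\le\chi\le1$, and \eqref{eq:factor} gives \eqref{eq:Lw}. We multiply \eqref{eq:Lw} by $\partial_\xi\varphi$, with $\varphi\in C_c^\infty(B_1)$, and integrate by parts twice on the left. This yields
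\[
\int A_+\nabla y\cdot\nabla\varphi+\chi\,(\partial_\eta y)(\partial_\xi\varphi)=0,
\]
which is \eqref{eq:div}. The symmetric part of $\mathcal A$ is $(1-\chi)A_++\chi\kappa A_-$, whence the lower bound.
\end{proof}

De Giorgi's theorem controls only the derivative $y$. This is enough, because $\nabla y$ controls $L_+w$ through \eqref{eq:Lw}.

\begin{prop}[H\"older continuity of the gradient of strong solutions]\label{prop:strong}
There exists $\alpha_0=\alpha_0(\lambda,\Lambda)\in(0,1)$ such that every $w$ as in Lemma~\ref{lem:eq} satisfies $\|w\|_{C^{1,\alpha_0}(B_{1/2})}\le C\|w\|_{L^\infty(B_1)}$.
\end{prop}
\begin{proof}
We may assume that $|w|\le1$. Let $\zeta\in C_c^\infty(B_1)$ be a cutoff equal to $1$ on $B_{7/8}$. Caccioppoli's inequality with the cutoff $\zeta^2$ gives $\|\zeta^2\nabla y\|_{L^2}\le C\|\zeta y\|_{L^2}$. Integrating by parts,
\[
\|\zeta y\|_{L^2}^2=\int\zeta^2y\,\partial_\xi w=-\int w\,\big(\zeta^2\partial_\xi y+2\zeta y\,\partial_\xi\zeta\big)\le C\|\zeta y\|_{L^2}.
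\]
So $\|y\|_{L^2(B_{7/8})}\le C$, and Theorem~\ref{thm:DG} gives $\|y\|_{C^{\alpha_0}(B_{3/4})}\le C$.

Let $x\in B_{5/8}$ and $r\le1/16$. Caccioppoli's inequality for $y-y(x)$ gives
\[
\int_{B_r(x)}|\nabla y|^2\le\frac C{r^2}\int_{B_{2r}(x)}|y-y(x)|^2\le Cr^{1+2\alpha_0}.
\]
By \eqref{eq:Lw} and Cauchy--Schwarz, the function $h=\one_{B_{5/8}}L_+w$ satisfies $\int_{B_r(x)}|h|\le Cr^{2+\alpha_0}$. By covering, this holds for every ball in $\R^3$. Lemma~\ref{lem:pot} then provides $P$ with $L_+P=h$ and $\|P\|_{C^{1,\alpha_0}(B_1)}\le C$. The difference $w-P$ is bounded and solves $L_+(w-P)=0$ in $B_{5/8}$, so all its derivatives are bounded in $B_{1/2}$.
\end{proof}

To pass to viscosity solutions we squeeze a strong solution between the sup- and inf-convolutions. The strong solution solves a double obstacle problem, which we reach through the bounded penalisation of Lewy and Stampacchia.

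\begin{lemma}[Approximation by strong solutions]\label{lem:approx}
Let $u\in C(\overline{B_1})$ belong to $\mathcal S(A_+,A_-)$ in $B_1$, let $B=B_{3/4}$, and let $\sigma>0$. There exists $w\in W^{2,4}_{\rm loc}(B)$ with $|w-u|\le2\sigma$ and $(L_+w)(L_-w)\le0$ almost everywhere in $B$.
\end{lemma}
\begin{proof}
Let $u^\eps$ and $u_\eps$ be the sup- and inf-convolutions of $u$ \cite[Section~5.1]{CC}. We take $\eps$ so small that $u-\sigma\le u_\eps\le u\le u^\eps\le u+\sigma$ in $B$ and that, in the viscosity sense in $B$,
\[
\max(L_+u^\eps,L_-u^\eps)\ge0\qquad\text{and}\qquad\min(L_+u_\eps,L_-u_\eps)\le0 .
\]
Set $\underline u=u^\eps-2\sigma$ and $\overline u=u_\eps+2\sigma$. Then $u-2\sigma\le\underline u\le u-\sigma$ and $u+\sigma\le\overline u\le u+2\sigma$. Since $\underline u$ is semiconvex and $\overline u$ is semiconcave, both are Lipschitz and there is $R>0$ such that $L_+\underline u\ge-R$ and $L_+\overline u\le R$ as distributions.

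For $0<\tau<\sigma$ let $\theta(s)=\min\big(1,(1+s/\tau)^+\big)$ and let $\Theta\ge0$ be a primitive of $\theta$. The energy
\[
\int_B\tfrac12A_+\nabla w\cdot\nabla w+R\,\Theta(w-\overline u)+R\,\Theta(\underline u-w)
\]
is strictly convex and coercive on $\underline u+H_0^1(B)$. Its minimiser $w_\tau$ solves
\[
L_+w_\tau=R\,\theta(w_\tau-\overline u)-R\,\theta(\underline u-w_\tau).
\]
On $\{w_\tau>\overline u\}$ the right-hand side equals $R$. Testing against $(w_\tau-\overline u)^+$ and using $L_+\overline u\le R$ shows that $w_\tau\le\overline u$. In the same way $w_\tau\ge\underline u$.

Since $|L_+w_\tau|\le R$, a subsequence converges as $\tau\to0$, locally uniformly and weakly in $W^{2,4}_{\rm loc}(B)$. The limit satisfies $\underline u\le w\le\overline u$ and
\[
L_+w\le0\ \text{ in }\{w<\overline u\},\qquad L_+w\ge0\ \text{ in }\{w>\underline u\}.
\]
At almost every $x$ the function $w$ has a second-order Taylor expansion given by its weak derivatives \cite[Proposition~2.2]{CCKS}. If $L_+w(x)<0$ at such a point then $w(x)=\underline u(x)$, so $w$ touches $\underline u$ from above. Hence $\max(L_+w(x),L_-w(x))\ge0$, that is, $L_-w(x)\ge0$. If $L_+w(x)>0$ then $w$ touches $\overline u$ from below, and $L_-w(x)\le0$.
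\end{proof}

The estimate of Proposition~\ref{prop:strong} does not depend on $\sigma$, so it passes to the limit.

\begin{cor}[Regularity in the switching class]\label{cor:S}
There exists $C_0=C_0(\lambda,\Lambda)\ge1$ such that, if $\phi\in\mathcal S(A_+,A_-)$ in $B_{1/2}$ and $|\phi|\le1$, then $\phi$ is differentiable at $0$, $|\nabla\phi(0)|\le C_0$, and
\[
|\phi(x)-\phi(0)-\nabla\phi(0)\cdot x|\le C_0|x|^{1+\alpha_0}\quad\text{in }B_{1/4}.
\]
\end{cor}
\begin{proof}
We apply Lemma~\ref{lem:approx} to $u(x)=\phi(x/4)$, apply Proposition~\ref{prop:strong} to the approximations in $B_{1/2}$, and let $\sigma\to0$. This bounds $\phi$ in $C^{1,\alpha_0}(B_{1/16})$. For $|x|\ge1/16$ the inequality follows from $|\phi|\le1$ after enlarging $C_0$.
\end{proof}

Variable coefficients and right-hand sides now follow from Caffarelli's perturbation argument \cite[Chapter~8]{CC}.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
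Let $\alpha=\alpha_0/2$ and fix $\rho\le1/4$ with $2C_0\rho^{\alpha_0}\le\rho^\alpha$. We claim that there is $\delta>0$ such that, if $|u|\le1$, $N\le\delta$, and $A_\pm$ oscillate by at most $\delta$, then $|u-l|\le\rho^{1+\alpha}$ in $B_\rho$ for some affine function $l$ with coefficients bounded by $C_0$. If not, take counterexamples with $\delta\to0$. They are equicontinuous by Theorem~\ref{thm:KS}. A subsequence converges locally uniformly to an element of $\mathcal S(A_+^\infty,A_-^\infty)$, where $A_\pm^\infty$ are constant, and this contradicts Corollary~\ref{cor:S}.

The function $\rho^{-1-\alpha}(u-l)(\rho x)$ satisfies the hypotheses of the claim again. Iterating gives a $C^{1,\alpha}$ expansion of $u$ at the origin. Around any point of $B_{1/2}$ the hypotheses hold after restricting to a small ball, rescaling, and dividing by a multiple of $\|u\|_{L^\infty}+N$.
\end{proof}

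\section{Compactness}\label{sec:compact}

In this section we show that rescaled solutions of \eqref{eq:fbp} converge to elements of the switching class. All solutions here have coefficients between $\lambda I$ and $\Lambda I$. We use the barrier
\begin{equation}\label{eq:barrier}
\psi_0(x)=\frac{|x|^{-\mu}-1}{\mu},\quad \mu=\frac{2\Lambda}\lambda,\qquad\text{for which}\qquad\M^-(D^2\psi_0)=\lambda|x|^{-\mu-2}>0 .
\end{equation}
It is positive in $B_1$, negative outside, and has unit gradient on $\partial B_1$. First we obtain a modulus of continuity from a crude form of the jump condition.

\begin{lemma}[Equicontinuity]\label{lem:holder}
Let $v$ be a solution in $B_1$ with $|v|\le1$, with right-hand sides bounded by $1$, and with jump function defined and valued in $[1/2,2]$ for $|q|\ge1$. Then $v$ has a H\"older bound in $\overline{B_{1/2}}$ which depends only on $\lambda$ and $\Lambda$.
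\end{lemma}
\begin{proof}
No function $3\psi^+-\psi^-$ with $|\nabla\psi|\ge1$ can touch $v$ from below at a zero. The same is true for $-v$, since otherwise $\frac13(-3\psi)^+-(-3\psi)^-$ would touch $v$ from above. So $v$ and $-v$ play symmetric roles. Fix a zero $z\in B_{3/4}$ and set
\[
M_\pm(r)=r+\sup_{B_r(z)}v^\pm .
\]

\emph{Step 1: the two phases are comparable.} Let $r\le1/16$ and let $x\in B_r(z)$ with $v(x)>0$. Let $d\le r$ be the distance from $x$ to $\{v=0\}$ and let $m=\sup_{B_{2d}(x)}v^-$. Set
\[
\psi=b\,d\,\psi_0\Big(\frac{\cdot-x}{d}\Big),\qquad b=C_1\Big(1+\frac md\Big).
\]
We choose $C_1\ge1$ so large that $\M^-(D^2\psi)>1$ in $B_{2d}(x)\setminus\{x\}$ and $\psi\le-m$ on $\partial B_{2d}(x)$. Then $\psi\le v$ in $B_{2d}(x)\setminus B_d(x)$. Indeed this holds on the boundary, and at a negative interior minimum of $v-\psi$ we would have $v<0$, which contradicts the equation.

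Suppose that $v(x)\ge C_2bd$ with $C_2$ large. Harnack's inequality in $B_d(x)$ gives $v\ge3\psi$ on $\partial B_{d/2}(x)$, and so in $B_d(x)\setminus B_{d/2}(x)$ by comparison. Then $3\psi^+-\psi^-$ touches $v$ from below at a zero on $\partial B_d(x)$, where $|\nabla\psi|=b\ge1$. This is impossible. Hence $v(x)\le C(m+d)$, and by symmetry
\begin{equation}\label{eq:compare}
M_\pm(r)\le C\,M_\mp(3r).
\end{equation}

\emph{Step 2: their product decays.} Both $v^+$ and $v^-$ satisfy $\M^+(D^2v^\pm)\ge-1$ in $B_1$. For $r\le1/4$ one of them, say $v^+$, vanishes on at least half of $B_{r/2}(z)$. The weak Harnack inequality for $\sup_{B_r(z)}v^+-v^+$ gives
\[
\sup_{B_{r/2}(z)}v^+\le(1-c)\sup_{B_r(z)}v^++r^2
\]
for some $c\in(0,1/4]$, so that $M_+(r/2)\le(1-c)M_+(r)$. Iterating, $M_+(r)M_-(r)\le Cr^{2\beta}$ for some $\beta>0$. By \eqref{eq:compare}, $M_\pm(r)^2\le CM_+(3r)M_-(3r)\le Cr^{2\beta}$.

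\emph{Step 3: conclusion.} Let $x,x'\in\overline{B_{1/2}}$ with $s=|x-x'|$ small. If $\dist(x,\{v=0\})\le\sqrt s$ then $|v(x)|+|v(x')|\le Cs^{\beta/2}$ by Step 2. Otherwise $v$ solves a linear equation in $B_{\sqrt s}(x)$, and Theorem~\ref{thm:KS} bounds $|v(x)-v(x')|$ by a positive power of $s$.
\end{proof}

Next we identify the limits. The lemma below treats large solutions, where $e_k=0$ and $\eps_k=1$, together with flat solutions, where $|e_k|=1$ and $\eps_k\to0$.

\begin{lemma}[Limits lie in the switching class]\label{lem:limit}
Let $v_k$ be solutions in $B_1$ with data $A^k_\pm$, $f^k_\pm$, $g_k$. Let $|e_k|\le1$ and $\eps_k\in(0,1]$, and suppose that $\phi_k=(v_k-e_k\cdot x)/\eps_k$ satisfies $|\phi_k|\le1$. Assume the following.
\begin{enumerate}
\item $A_\pm^k$ converge uniformly to constant matrices $A_\pm^\infty$, and $\|f_\pm^k\|_{L^\infty}=o(\eps_k)$.
\item For each compact $Q\subseteq\R^3\setminus\{0\}$, the quantity $g_k(x,e_k+\eps_kq)$ is defined on $B_1\times Q$ for large $k$ and equals $1+o(\eps_k)$ uniformly there.
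\end{enumerate}
Let $\phi_*(x)=\liminf_{k\to\infty,\,x'\to x}\phi_k(x')$, and let $\phi^*$ be the corresponding upper limit. Then, in the viscosity sense,
\[
\min(L_+^\infty\phi_*,L_-^\infty\phi_*)\le0\qquad\text{and}\qquad\max(L_+^\infty\phi^*,L_-^\infty\phi^*)\ge0 .
\]
\end{lemma}
\begin{proof}
Suppose that $\phi_*-\varphi$ has a local minimum at $x_0$, where $\varphi$ is a quadratic polynomial with $L_+^\infty\varphi>0$ and $L_-^\infty\varphi>0$. We can always make such a minimum strict by subtracting a small multiple of $|x-x_0|^2$ from $\varphi$.

We may assume that $\nabla\varphi(x_0)\ne0$. If not, let $\omega$ be a unit eigenvector of $D^2\varphi$ with eigenvalue $\nu>0$. For small $t>0$ the function $\phi_*-\varphi-t|\omega\cdot(x-x_0)|$ has a local minimum at a point $x_t$ near $x_0$. Replacing $\omega$ by $-\omega$ if necessary, $\omega\cdot(x_t-x_0)\ge0$. Then $\varphi_t=\varphi+t\,\omega\cdot(x-x_0)$ has the same Hessian as $\varphi$, and $\phi_*-\varphi_t$ has a local minimum at $x_t$. Moreover
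\[
\omega\cdot\nabla\varphi_t(x_t)=\nu\,\omega\cdot(x_t-x_0)+t>0 .
\]

Let $Q\not\ni0$ be a compact neighbourhood of $\nabla\varphi(x_0)$. Choose $\tau_k>0$ with $\tau_k=o(\eps_k)$ and $|g_k(x,e_k+\eps_kq)-1|\le\tau_k$ on $B_1\times Q$. Set
\[
a_k=1+2\tau_k\qquad\text{and}\qquad\hat v_k=v_k^+/a_k-v_k^- .
\]
Since $|v_k|\le2$ we have $|\hat v_k-v_k|\le4\tau_k=o(\eps_k)$. So $(\hat v_k-e_k\cdot x)/\eps_k$ also has lower limit $\phi_*$. Along a subsequence there are then points $x_k\to x_0$ and constants $t_k$ such that $\psi_k=e_k\cdot x+\eps_k\varphi+t_k$ touches $\hat v_k$ from below at $x_k$. Equivalently, $a_k\psi_k^+-\psi_k^-$ touches $v_k$ from below at $x_k$.

If $v_k(x_k)\neq0$, the equation in that phase gives $\tr(A_\pm^k(x_k)D^2\varphi)\le o(1)$ for one choice of sign. If $v_k(x_k)=0$, the jump condition gives $a_k\le1+\tau_k$. Both are false for large $k$. The proof for $\phi^*$ is the same with $a_k=1-2\tau_k$.
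\end{proof}

In the flat case Lemma~\ref{lem:holder} does not control $\phi_k$. We use instead that the interface is confined to a thin strip.

\begin{lemma}[Convergence in the flat case]\label{lem:flatconv}
In the setting of Lemma~\ref{lem:limit} suppose that $|e_k|=1$ and $\eps_k\to0$. Then a subsequence of $\phi_k$ converges locally uniformly in $B_1$ to an element of $\mathcal S(A_+^\infty,A_-^\infty)$.
\end{lemma}
\begin{proof}
We may assume that $e_k\to e$. On compact subsets of $B_1\cap\{\pm e\cdot x>0\}$ we have $\pm v_k>0$ for large $k$, so $L_\pm^k\phi_k\to0$ uniformly there. By Theorem~\ref{thm:KS} a subsequence converges locally uniformly away from the plane $e^\perp$, to a function $\phi$ with $L^\infty_\pm\phi=0$ in $\{\pm e\cdot x>0\}$. Let $\phi_*\le\phi^*$ be the lower and upper limits of this subsequence. It suffices to show that they are equal.

Let $\overline{B_{4s}(x)}\subseteq B_1$ and let $m$ and $M$ be the infimum of $\phi_*$ and the supremum of $\phi^*$ over this closed ball. Suppose that $M>m$. Choose $x'=x\pm se$ with $|x'\cdot e|\ge s$. Both $\phi-m$ and $M-\phi$ are non-negative solutions in $B_s(x')$. One of them, say $\phi-m$, is at least $(M-m)/2$ at $x'$. By Harnack's inequality it is at least $c(M-m)$ in $\overline{B_{s/2}(x')}$.

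By Lemma~\ref{lem:limit} and \eqref{eq:barrier} we may compare $\phi_*-m$ with a multiple of $\psi_0((\cdot-x')/3s)$ in $B_{3s}(x')\setminus B_{s/2}(x')$. This gives $\phi_*-m\ge c'(M-m)$ in $\overline{B_{2s}(x')}\supseteq\overline{B_s(x)}$, with $c'=c'(\lambda,\Lambda)>0$. So $\sup\phi^*-\inf\phi_*$ decreases by the factor $1-c'$ when the radius is divided by four. Iterating gives $\phi^*(x)=\phi_*(x)$.
\end{proof}

\section{Lipschitz regularity}\label{sec:lip}

In this section we prove Theorem~\ref{thm:lip} and then discuss its sharpness. The data $A_\pm$, $f_\pm$, $g$ are fixed, and constants may depend on them. Throughout, $u$ is a solution, $z\in B_{3/4}$ is a zero of $u$, $0<r\le1/8$, and
\[
\ell(r)=\frac1r\sup_{B_r(z)}|u| .
\]
Our goal is to bound $\ell(r)$ as $r\to0$. First we show that large solutions are nearly linear.

\begin{prop}[Large solutions]\label{prop:large}
For every $\rho\in(0,1/4]$ there exist $r_1>0$ and $K$ such that the following holds. If $r\le r_1$ and $\ell(r)\ge K$ then there is $p\in\R^3$ with $|p|\le C_0\ell(r)$ and
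\[
|u-p\cdot(x-z)|\le2C_0\rho^{1+\alpha_0}\,r\,\ell(r)\quad\text{in }B_{\rho r}(z).
\]
\end{prop}
\begin{proof}
Otherwise there are counterexamples $u_k$, $z_k$, $r_k$ with $z_k$ convergent, $r_k\to0$, and $\ell_k=\ell(r_k)\to\infty$. Let $v_k(x)=u_k(z_k+r_kx)/(r_k\ell_k)$. By Lemma~\ref{lem:scale} and \eqref{eq:g}, Lemma~\ref{lem:holder} applies to $v_k$ for large $k$, and Lemma~\ref{lem:limit} applies with $e_k=0$ and $\eps_k=1$. So a subsequence converges uniformly in $B_{1/2}$ to a function $\phi$ in a switching class, with $|\phi|\le1$ and $\phi(0)=0$. By Corollary~\ref{cor:S} the vector $p=\ell_k\nabla\phi(0)$ has the required properties for large $k$, a contradiction.
\end{proof}

To go further we must measure flatness in a way that accounts for the jump exactly.

\begin{definition}[Flatness]
For $|p|\ge K_0$ let $u_p=u^+/g(z,p)-u^-$. We say that $u$ is \emph{$(p,\eps,r)$-flat} if $|u_p-p\cdot(x-z)|\le\eps r|p|$ in $B_r(z)$.
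\end{definition}

\begin{prop}[Flat solutions]\label{prop:flat}
For every $\rho\in(0,1/4]$ there exists $\delta>0$ such that the following holds. Suppose that $u$ is $(p,\eps,r)$-flat with
\begin{equation}\label{eq:small}
\eps\le\delta,\qquad|p|\ge1/\delta,\qquad r^\gamma\le\delta\eps .
\end{equation}
Then there is $p'\in\R^3$ with $|p'-p|\le C_0\eps|p|$ and
\[
|u_p-p'\cdot(x-z)|\le2C_0\rho^{1+\alpha_0}\,\eps r|p|\quad\text{in }B_{\rho r}(z).
\]
\end{prop}
\begin{proof}
Otherwise there are counterexamples with $z_k$ convergent and $\delta_k\to0$. We rescale as in Lemma~\ref{lem:scale} with $\ell=|p_k|$ and $c=g(z_k,p_k)$, and we set $e_k=p_k/|p_k|$. The resulting solutions satisfy $|v_k-e_k\cdot x|\le\eps_k$ in $B_1$. Their right-hand sides are $O(r_k/|p_k|)=o(\eps_k)$. For bounded $q$, \eqref{eq:g} and \eqref{eq:small} give
\[
g_k(x,e_k+\eps_kq)=\frac{g\big(z_k+r_kx,\ p_k+\eps_k|p_k|q\big)}{g(z_k,p_k)}=1+O(r_k^\gamma)+o(\eps_k)=1+o(\eps_k).
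\]
By Lemma~\ref{lem:flatconv} a subsequence of $(v_k-e_k\cdot x)/\eps_k$ converges locally uniformly to a function $\phi$ in a switching class, with $|\phi|\le1$ and $\phi(0)=0$. By Corollary~\ref{cor:S} the vector $p'=p_k+\eps_k|p_k|\nabla\phi(0)$ has the required properties for large $k$, a contradiction.
\end{proof}

Iterating this result shows that the slope of a flat solution can no longer grow.

\begin{cor}[Flat solutions grow linearly]\label{cor:flat}
There exist $\delta\in(0,1)$ and $C$ such that, if $u$ is $(p,\delta,r)$-flat with $|p|\ge2/\delta$ and $r^\gamma\le\delta^2$, then $\ell(s)\le C|p|$ for every $s\le r$.
\end{cor}
\begin{proof}
Fix $\rho\le1/4$ with $2C_0\rho^{\alpha_0}\le1/8$ and $\rho^\gamma\le1/2$, and take $\delta$ from Proposition~\ref{prop:flat}. By \eqref{eq:g} we may decrease $\delta$ so that $C_0\delta\le1/8$, $1/(2\delta)\ge K_0$, and
\[
\tfrac12\le g(x,q)\le2,\qquad|q|\,|\nabla_qg(x,q)|\le\frac1{64C_0}\qquad\text{for }|q|\ge\frac1{2\delta}.
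\]
Suppose that $u$ is $(p,\eps,r)$-flat and that \eqref{eq:small} holds, and let $p'$ be given by the proposition. Then $|p'-p|\le|p|/8$, so $|g(z,p')-g(z,p)|\le\eps/32$. Also $|u_p|\le2\rho r|p|$ in $B_{\rho r}(z)$. Therefore, in that ball,
\[
|u_{p'}-u_p|=u_p^+\,\Big|\frac{g(z,p)}{g(z,p')}-1\Big|\le\frac\eps8\,\rho r|p|
\]
and
\[
|u_{p'}-p'\cdot(x-z)|\le\frac\eps4\,\rho r|p|\le\frac\eps2\,\rho r|p'| .
\]
So $u$ is $(p',\eps/2,\rho r)$-flat, and $(\rho r)^\gamma\le\delta\eps/2$.

We start from $\eps=\delta$ and $p_0=p$, and obtain slopes $p_j$ with $|p_{j+1}-p_j|\le C_0\delta\,2^{-j}|p_j|$. Since $2C_0\delta\le1/4$ we have $|p|/2\le|p_j|\le2|p|$. Thus \eqref{eq:small} persists and $u$ is $(p_j,2^{-j}\delta,\rho^jr)$-flat for every $j$. It follows that $|u|\le2|u_{p_j}|\le8|p|\rho^jr$ in $B_{\rho^jr}(z)$, which is the claim with $C=8/\rho$.
\end{proof}

We now have every ingredient of the main result.

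\begin{proof}[Proof of Theorem~\ref{thm:lip}]
Let $\delta$ be as in Corollary~\ref{cor:flat} and fix $\rho\le1/4$ with $2C_0\rho^{\alpha_0}\le\delta/4$. Let $r_1\le1/8$ and $K$ be given by Proposition~\ref{prop:large} for this $\rho$. We may assume that $r_1^\gamma\le\delta^2$, that $K\ge4/\delta$, and that $|1/g(x,p)-1|\le\delta/4$ for $|p|\ge K/2$. For $r\le r_1$ there are three cases.
\begin{itemize}
\item Case 1: $\ell(r)<K$. Then $\ell(\rho r)\le K/\rho$.
\item Case 2: $\ell(r)\ge K$, and the vector $p$ of Proposition~\ref{prop:large} satisfies $|p|\le\ell(r)/2$. Then $\ell(\rho r)\le|p|+\frac\delta4\ell(r)\le\ell(r)$.
\item Case 3: $\ell(r)\ge K$ and $|p|>\ell(r)/2$. In $B_{\rho r}(z)$ we have $|u-p\cdot(x-z)|\le\frac\delta2\rho r|p|$ and $|u_p-u|\le\frac\delta4|u|\le\frac\delta2\rho r|p|$. So $u$ is $(p,\delta,\rho r)$-flat, and Corollary~\ref{cor:flat} gives $\ell(s)\le C|p|\le C\ell(r)$ for all $s\le\rho r$.
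\end{itemize}
We apply this to $r=\rho^jr_1$ for $j=0,1,\dots$ We have $\ell(\rho^jr_1)\le\max(\ell(r_1),K/\rho)$ up to and including the first $j$ at which Case 3 occurs, if there is one. From then on Case 3 bounds all smaller scales. Writing $H=1+\|u\|_{L^\infty(B_1)}$, we conclude that
\begin{equation}\label{eq:growth}
\sup_{B_r(z)}|u|\le CHr\qquad\text{for every zero }z\in B_{3/4}\text{ and every }r\le r_1 .
\end{equation}

Finally let $x\in B_{1/2}$ with $u(x)\ne0$, and let $d=\min\big(r_1/2,\dist(x,\{u=0\})\big)$. Then $|u|\le CHd$ in $B_d(x)$. This follows from \eqref{eq:growth} if $d<r_1/2$ and is immediate otherwise. In that ball $u$ solves a single linear equation, so Theorem~\ref{thm:linear}, rescaled and with two equal operators, gives $|\nabla u(x)|\le CH$. A continuous function on $B_{1/2}$ with this gradient bound away from its zero set is $CH$-Lipschitz.
\end{proof}

We close by recalling why the dimension cannot be raised. The construction, in which the two operators are exchanged by swapping two planar factors, is that of \cite{FR}. We include it only to check that it applies to our jump condition.

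\begin{example}[Dimension four]\label{ex:four}
For $(x,y)\in\R^2\times\R^2$ let $L_+=\Delta_x+\eps\Delta_y$ and $L_-=\eps\Delta_x+\Delta_y$. In the variables $(x,y')=(x,y/\sqrt\eps)$ the operator $L_+$ is the Laplacian and the cone $\{|x|>|y|\}$ becomes $\{|x|>\sqrt\eps\,|y'|\}$. This cone meets $S^3$ in the complement of a thin tube around a circle. A circle has zero capacity in $S^3$, so the first Dirichlet eigenvalue of that domain tends to $0$ with $\eps$. For small $\eps$ there is therefore a positive solution $h(|x|,|y|)$ of $L_+h=0$ in the cone which vanishes on its boundary and is homogeneous of some degree $\beta\in(0,1)$. Set
\[
u=h(|x|,|y|)\ \text{ if }|x|\ge|y|,\qquad u=-h(|y|,|x|)\ \text{ if }|x|\le|y| .
\]
As a function of $(|x|,|y|)$, $u$ is odd across the diagonal, so it is $C^{1,1}$ away from the origin. At the origin no Lipschitz function touches $u$ from either side. Hence $u$ solves \eqref{eq:fbp} with $f_\pm=0$ and $g=1$, and it satisfies \eqref{eq:ineq} with $N=0$. It is not Lipschitz. Adding dummy variables gives examples in every higher dimension.
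\end{example}

\begin{remark}[What survives in higher dimensions]
In $\R^n$ the proof of Lemma~\ref{lem:factor} works whenever the ordered eigenvalues of $A_+^{-1}A_-$ satisfy $\mu_2=\dots=\mu_{n-1}$. Apart from the values of some exponents, nothing else above depends on the dimension. Both theorems therefore hold in $\R^n$ if this condition is met at every point. It is automatic for $n\le3$, and it fails in Example~\ref{ex:four}.
\end{remark}

\appendix
\section{Tools from regularity theory}\label{sec:tools}

In this section we state the classical estimates used above. The first does not require symmetric coefficients.

\begin{theorem}[De Giorgi]\label{thm:DG}
Let $\mathcal A$ be a measurable matrix field with $|\mathcal A|\le\Lambda'$ and $\mathcal Av\cdot v\ge\lambda'|v|^2$, where $\lambda'>0$. Let $y\in H^1(B_{7/8})$ be a weak solution of $\nabla\cdot(\mathcal A\nabla y)=0$. Then $\|y\|_{C^{\alpha_0}(B_{3/4})}\le C\|y\|_{L^2(B_{7/8})}$, where $\alpha_0\in(0,1)$ and $C$ depend only on $\lambda'$ and $\Lambda'$. Moreover Caccioppoli's inequality $\int\zeta^2|\nabla y|^2\le C\int|\nabla\zeta|^2y^2$ holds in any domain where $y$ is a solution, for every cutoff $\zeta$ supported there.
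\end{theorem}
\begin{proof}
See \cite[Theorem~8.24]{GT}. The second inequality follows by testing against $\zeta^2y$.
\end{proof}

\begin{theorem}[Krylov--Safonov]\label{thm:KS}
There exist $\beta,t,C>0$, depending only on $\lambda$ and $\Lambda$, such that the following hold for bounded $v\in C(B_r)$, with inequalities understood in the viscosity sense.
\begin{enumerate}
\item Weak Harnack inequality: if $v\ge0$ and $\M^-(D^2v)\le N$ then
\[
\Big(r^{-3}\int_{B_{r/2}}v^t\Big)^{1/t}\le C\Big(\inf_{B_{r/2}}v+Nr^2\Big).
\]
\item Harnack inequality: if in addition $\M^+(D^2v)\ge-N$ then $\sup_{B_{r/2}}v\le C(\inf_{B_{r/2}}v+Nr^2)$.
\item H\"older estimate: if $\M^-(D^2v)\le N$ and $\M^+(D^2v)\ge-N$ then
\[
r^\beta[v]_{C^\beta(B_{r/2})}\le C\big(\|v\|_{L^\infty(B_r)}+Nr^2\big).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite[Theorems~4.3 and~4.8 and Proposition~4.10]{CC}.
\end{proof}

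\begin{lemma}[Potentials of Morrey densities]\label{lem:pot}
Let $A_+$ be constant and $\alpha_0\in(0,1)$. Let $h\in L^1(\R^3)$ be supported in $B_1$ and satisfy $\int_{B_r(x)}|h|\le r^{2+\alpha_0}$ for every ball. Then there is $P$ with $L_+P=h$ and $\|P\|_{C^{1,\alpha_0}(B_1)}\le C(\lambda,\Lambda,\alpha_0)$.
\end{lemma}
\begin{proof}
Let $P=\Gamma*h$, where the fundamental solution $\Gamma$ of $L_+$ satisfies $|D^j\Gamma(x)|\le C|x|^{-1-j}$ for $j\le2$. Summing over dyadic annuli gives
\[
\int_{B_s(x)}\frac{|h(\zeta)|}{|x-\zeta|^2}\,d\zeta\le Cs^{\alpha_0}\qquad\text{and}\qquad\int_{\R^3\setminus B_s(x)}\frac{|h(\zeta)|}{|x-\zeta|^3}\,d\zeta\le Cs^{\alpha_0-1}.
\]
The first inequality bounds $P$ and $\nabla P$ in $B_1$. To estimate $\nabla P(x)-\nabla P(x')$, we split the integral at $|x-\zeta|=2|x-x'|$. We use the first inequality on the inner region, and the mean value theorem with the second on the outer region. Each part is at most $C|x-x'|^{\alpha_0}$.
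\end{proof}

\end{document}
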